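\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hf}{\tfrac12}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Symplectic Homology of Milnor Fibres and Jet Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the positive symplectic homology of the Milnor fibre of {\em any} isolated complete intersection singularity is the stable compactly supported cohomology of the jet schemes of the singularity. The action filtration corresponds to the order of vanishing of jets. As an application, the cohomology of the jet schemes of a rational singularity stabilizes in the top degrees, and the stable groups are symplectic invariants of the Milnor fibre.
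\end{abstract}

\maketitle

\section{Introduction}

A theorem of Viterbo \cite{Vit,Abo} gives an isomorphism
\begin{equation}\label{eq:viterbo}
SH_\ast(D^\ast Q;\Z_2)\cong H_\ast(\Lambda Q;\Z_2)
\end{equation}
between the symplectic homology of the disc cotangent bundle of a closed manifold and the homology of its free loop space. When $Q$ is a sphere, $D^\ast Q$ is the Milnor fibre of a node. The symplectic homology of other Milnor fibres has been computed in special families, by means of periodic Reeb flows \cite{KvK}, mirror symmetry \cite{LU,EL}, or orbifold compactifications \cite{GS}. For general singularities, McLean \cite{McL16} related the lowest index of a Reeb orbit on the link to the minimal discrepancy.

We prove an analogue of \eqref{eq:viterbo} for all isolated complete intersection singularities. The role of the loops is played by arcs through the singular point.

Let $F:(\C^n,0)\to(\C^c,0)$ define an isolated complete intersection singularity $X$ of dimension $N=n-c\geqslant1$. We take the embedding to be minimal, so that $dF(0)=0$. Fix $v\in\C^c$ spanning a line that is not contained in the discriminant of $F$. For $0<\delta\ll\eps\ll1$, the Milnor fibre
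\[W_{\eps,\delta}:=\{z\in\C^n\::\:|z|\leqslant\eps,\ F(z)=\delta v\}\]
is a Liouville domain with the form $\lambda_0/\pi\eps^2$, where $\lambda_0=\hf\sum(x_jdy_j-y_jdx_j)$. Its completion does not depend on $\eps$ and $\delta$, and we write $W$ when they do not matter. The $m$-jets of arcs in $X$ centred at the origin form the affine variety
\[J_m:=\left\{a=a_1\tau+\cdots+a_m\tau^m\::\:a_i\in\C^n,\ F(a)\equiv0\bmod\tau^{m+1}\right\}.\]
Let $J_m^{(l,k]}\subset J_m$ be the locally closed subset where $l<\ord_\tau a\leqslant k$, and put
\[d:=N(2m+1).\]
All (co)homology is taken with coefficients in an arbitrary field $\K$.

\begin{theorem}\label{thm:main}
There is a constant $A_0$, depending only on $F$ and $v$, with the following property. Let $0\leqslant l<k$ and $m\geqslant A_0(k+2)$ be integers. If $\eps$ is small in terms of $k$, and $\delta$ is small in terms of $\eps$ and $m$, then $l+\hf$ and $k+\hf$ are admissible slopes for $W_{\eps,\delta}$, and
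\[SH_j^{(l+\frac12,\,k+\frac12)}(W_{\eps,\delta})\cong H_c^{d+1-j}\big(J_m^{(l,k]}\big)\qquad\text{for all }j\in\Z.\]
\end{theorem}

The left-hand side is symplectic homology in an action window (Section~\ref{sec:sh}). Letting the window grow, we obtain the whole positive symplectic homology. For $k\leqslant k'$, let $\beta_j(k,k')$ be the rank of the extension by zero
\[H_c^{d+1-j}\big(J_m^{(0,k]}\big)\to H_c^{d+1-j}\big(J_m^{(0,k']}\big).\]

\begin{theorem}\label{thm:limit}
The number $\beta_j(k,k')$ is independent of $m\geqslant A_0(k'+2)$, and
\[\dim SH_j^+(W)=\lim_{k\to\infty}\ \lim_{k'\to\infty}\beta_j(k,k').\]
\end{theorem}

The Milnor fibre is a bouquet of $N$-spheres, so $SH_j(W)\cong SH^+_j(W)$ unless $j\in\{0,1,N,N+1\}$. Both theorems are additive statements: products are not considered, and we do not claim that the isomorphisms are canonical.

The idea that arcs should compute Floer homology goes back to an observation of Seidel on a formula of Denef and Loeser \cite{DL}. It has been developed for a different invariant, the fixed point Floer homology of the iterated monodromy of a hypersurface. McLean \cite{McL19} constructed a spectral sequence for this invariant, and Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN} conjectured that it is the cohomology of a contact locus in the ambient space. Cases of this arc-Floer conjecture are proved in \cite{BP,PH}. McLean \cite{McLtalk} announced a proof by a jet version of the PSS map, and suggested that arcs should govern other Floer groups as well. See also \cite{Bud} on algebraic loops and symplectic cohomology.

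Our proof passes through the groups of Uljarevi\'c \cite{Ulj}, which depend on a symplectomorphism and on a slope. In Section~\ref{sec:jets} we compute them for a high power of the monodromy and a range of slopes. For hypersurfaces and the slope closest to zero this is a form of the arc-Floer conjecture for high iterates, for which we claim no priority. The map $\Phi$ used there follows McLean's idea. We show that it is invertible by a homotopy on Laurent expansions, with no resolution of singularities. In Section~\ref{sec:untwist} we remove the monodromy.

\subsection{Applications}

For rational singularities no limit is needed.

\begin{corollary}\label{cor:rational}
Let $N\geqslant2$, let $X$ be a rational singularity, and let $\alpha>0$ be the log canonical threshold of its maximal ideal. If $k\geqslant1$, $2\alpha(k+1)>j+N$ and $m\geqslant A_0(k+2)$, then
\[SH_j^+(W)\cong H_c^{N(2m+1)+1-j}(J_m).\]
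In particular, the right-hand side is independent of $m$ for large $m$.
\end{corollary}

The next corollary says that symplectic homology records the multiplicities of the arcs through the singular point.

\begin{corollary}\label{cor:orbits}
Let $k\geqslant1$ and $0<\delta\ll\eps\ll1$. Then $SH_\ast^{(k-\frac12,k+\frac12)}(W_{\eps,\delta})\neq0$ if, and only if, $X$ contains a formal arc of order exactly $k$. In this case the link $X\cap\{|z|=\eps\}$ has a closed Reeb orbit whose $\lambda_0$-action divided by $\pi\eps^2$ is within $\frac14$ of $k$.
\end{corollary}

\begin{corollary}\label{cor:galois}
If $F$ is polynomial, the numbers $\dim SH_j^+(W)$ do not change when an automorphism of the field $\C$ is applied to the coefficients of $F$.
\end{corollary}

\subsection{Conventions}

Signs are as in \cite{Ulj}: $dH=\omega(X_H,\cdot)$, and the differential counts solutions of $\partial_su+J(\partial_tu-X_H)=0$ from $s=-\infty$ to $s=+\infty$. The coordinates on the cylinder are $(s,t)\in\R\times\R/2\pi\Z$, and we put
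\[\tau:=e^{s+it},\qquad\D:=\partial_s+i\partial_t,\qquad\rho(z):=\hf|z|^2.\]
Floer complexes are graded by the holomorphic volume form $dz/dF$ on the fibres of $F$. Counts are signed by means of coherent orientations. No argument depends on an overall sign.

\section{Preliminaries}

\subsection{Filtered symplectic homology}\label{sec:sh}

Let $W$ be a graded Liouville domain of dimension $2N$. A number $a\neq0$ is an \textbf{admissible slope} if $|a|$ is not the period of a closed Reeb orbit. The Floer homology of a Hamiltonian of slope $a$ is denoted by $HF_\ast(W,a)$. It is finite-dimensional, and equals $H_{\ast+N}(W,\partial W)$ for small $a>0$.

For $a<b$, the group $SH_\ast^{(a,b)}(W)$ is the homology of the cone of the continuation map. It fits into the exact sequence
\[\cdots\to HF_j(W,a)\to HF_j(W,b)\to SH_j^{(a,b)}(W)\to HF_{j-1}(W,a)\to\cdots,\]
and there is a similar sequence for three slopes. We write $SH^{(0,b)}$ when $a>0$ is below all periods. The limit of these groups as $b\to\infty$ is $SH^+$. We use two standard facts \cite{Vit,Sei08,CO}.
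\begin{enumerate}
\item[(F1)] $HF_j(W,-a)$ is dual to $HF_{-j}(W,a)$, compatibly with continuation maps.
\item[(F2)] Suppose that the completions of $W$ and $W'$ are identified by an exact symplectomorphism which preserves the Liouville forms at infinity, and that the ratio of the two contact forms lies in $[C^{-1},C]$. Then there are transfer maps $SH^{(0,a)}(W)\to SH^{(0,b)}(W')$ for $b>Ca$, and likewise in the other direction, whose compositions are continuation maps.
\end{enumerate}

\subsection{The fibres of $F$}

Let $B_\eps\subset\C^n$ be the closed ball. Fix $\eps_0\leqslant1$ so that $F$ is defined near $B_{\eps_0}$ and is a submersion along $X\cap B_{\eps_0}\setminus0$. At a regular point $z$, let $P_z$ be the orthogonal projection onto $\ker dF(z)$, and let $Q_z$ be the right inverse of $dF(z)$ whose image is orthogonal to the kernel. Put $\nu(z):=z-P_zz$. On a fibre of $F$, the gradient of $\rho$ is $P_zz$ and the Liouville field is $\hf P_zz$.

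\begin{lemma}\label{lem:loj}
There are an integer $A\geqslant1$ and a constant $C_0$ such that the following holds.
\begin{enumerate}
\item $|\nu(z)|\leqslant C_0|z|^{1+1/A}$ for $z\in X\cap B_{\eps_0}\setminus0$.
\item If $w\in\C\setminus0$ is small, $z\in B_{\eps_0}$ and $|F(z)-wv|\leqslant|w|^A$, then $z$ is a regular point of $F$, and
\[|Q_z(wv)|+|Q_z(F(z)-wv)|\leqslant|w|^{1/A},\qquad|\nu(z)|\leqslant C_0|z|^{1+1/A}+|w|^{1/A}.\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{sec:tech}.

\subsection{Notation}\label{sec:notation}

Throughout Sections~\ref{sec:jets} and~\ref{sec:untwist} an integer $K\geqslant1$ is fixed, $k$ ranges over $0,\ldots,K$, and $\kappa:=k+\hf$. We fix $\eta>0$, small in terms of $K$ only. In particular, $\eta(K+1)C_K$ is much smaller than $1$, where $C_K$ is the constant of Lemma~\ref{lem:linear}. We then fix $\eps\leqslant\eps_0/2$ with $C_0\eps^{1/A}\leqslant\eta$, and integers
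\[M\geqslant A(K+2),\qquad m\geqslant AM.\]

Let $\mathcal J$ be the space of $\C^n$-valued polynomials of degree at most $m$. For a power series $q$, let $jq\in\mathcal J$ be its truncation. Put
\[\X^{>k}:=\left\{a\in\mathcal J\::\:\ord a>k,\ F(a)\equiv\tau^Mv\bmod\tau^{m+1}\right\}.\]
This is the zero set of the real polynomial
\[g_k(a):=|a_0|^2+\cdots+|a_k|^2+\left|j\big(F(a-a_0)-\tau^Mv\big)\right|^2.\]

\begin{definition}
A \textbf{block} for $\X^{>k}$ is a set $\N_k=\{g_k\leqslant\gamma,\ |a|\leqslant R\}$, where $R$ is large and $\gamma>0$ is small in terms of $R$. Its \textbf{exit face} is $\N_k^-:=\N_k\cap\{|a|=R\}$.
\end{definition}

By semialgebraic triviality \cite{Dur}, a block is a manifold with corners, and $H_\ast(\N_k,\N_k^-)$ is the Borel--Moore homology $H^{BM}_\ast(\X^{>k})$. We compute it by the Morse complex $CM_\ast(\N_k)$ of a gradient flow that enters through the face $\{g_k=\gamma\}$ and leaves through $\N_k^-$.

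\section{Jet morphisms}\label{sec:jets}

We consider maps from the cylinder to $\C^n$ that are holomorphic on one part and approach Floer trajectories on another. If the holomorphic part contains $\tau=0$, we take the $m$-jet there, and obtain a map $\Phi$ from chains on $\X^{>k}$ to a Floer complex. If it contains $\tau=\infty$, we take the polynomial part of the Laurent expansion, and obtain a map $\Psi$ in the other direction. We show that both compositions are isomorphisms on homology. All equations are semilinear, so the a priori bounds come from one linear estimate.

\subsection{The equation}

A \textbf{profile} is a smooth function $\chi:\R\to\R$ with $|\chi'|\leqslant1$. Put $b:=1-\chi'$ and $\theta:=e^{\chi(s)+it}$. The equation is
\begin{equation}\label{eq:main}
\D u=-b\Big[\kappa P_uu+Q_u\big(M\theta^Mv+(m+\hf)(F(u)-\theta^Mv)\big)-P_u\nabla G_{s,t}(u)\Big].
\end{equation}
Here $G$ is a Hamiltonian perturbation with $|\nabla G|\leqslant e^{(K+2)\chi}$ on the support of $b$. The estimates below are uniform in $G$, which is chosen last. Where $b=0$, the equation says that $u$ is holomorphic, and $\theta$ is a holomorphic coordinate.

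We use four kinds of profiles. Each comes with an interval $I$ containing the support of $b$. The last three are nondecreasing and depend on a level $\sigma\ll0$.
\begin{enumerate}
\item \textbf{Cylindrical} profiles are constant near $-\infty$ and near $+\infty$. Here $I=\R$.
\item $\chi^+_\sigma$ equals $s$ for $s\leqslant\sigma-1$ and $\sigma$ for $s\geqslant\sigma+1$. Here $I=[\sigma-1,\infty)$.
\item $\chi^-_\sigma$ equals $\sigma$ for $s\leqslant\sigma-1$ and $s$ for $s\geqslant\sigma+1$. Here $I=(-\infty,\sigma+1]$.
\item For $T\geqslant2$, $\chi_{\sigma,T}$ equals $\chi^+_\sigma(s+T)$ for $s\leqslant\sigma-1$ and $\chi_\sigma^-(s)$ for $s\geqslant\sigma-1$. Here $I=[\sigma-1-T,\sigma+1]$. For $0\leqslant T\leqslant2$ we put $\chi_{\sigma,T}:=(1-\frac T2)s+\frac T2\chi_{\sigma,2}$ and $I=[\sigma-3,\sigma+1]$.
\end{enumerate}
In the last three cases $|\chi-\sigma|\leqslant3$ on $I$.

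\begin{definition}
A solution is \textbf{confined} if $|u|\leqslant\eps$ and $|F(u)-\theta^Mv|\leqslant|\theta|^{AM}$ for $s\in I$. It is \textbf{strictly confined} if both inequalities hold with an extra factor $\hf$ on the right.
\end{definition}

By Lemma~\ref{lem:loj}, equation \eqref{eq:main} makes sense for confined maps. It has two consequences. Applying $dF$ and using $\D\theta^M=-bM\theta^M$, we find that
\begin{equation}\label{eq:E}
E:=e^{(m+\frac12)(s-\chi)}\big(F(u)-\theta^Mv\big)\quad\text{is a holomorphic function of }\tau.
\end{equation}
Next, put $V:=e^{-\kappa\chi}u$. Since $P_uu=u-\nu(u)$ and $|\theta|^{M/A}\leqslant e^{(K+2)\chi}$, Lemma~\ref{lem:loj} gives
\begin{equation}\label{eq:V}
|(\D+\kappa)V|\leqslant2(K+1)\eta|V|+Ce^{\chi}\ \text{ on }I,\qquad(\D+\kappa)V=0\ \text{ off }I.
\end{equation}

For constant profiles and for $\chi^-_\sigma$ we also allow a \textbf{variable slope}. This means that $\kappa$ in \eqref{eq:main} is replaced by a function $\kappa(s)$ which decreases from $\kappa'=k'+\hf$ to $\kappa$ on an interval $[s_0,s_0+1]$, where $k\leqslant k'\leqslant K$. Then \eqref{eq:V} holds with $\D+\kappa+b(\kappa(s)-\kappa)$ in place of $\D+\kappa$. Lemma~\ref{lem:linear} applies to this operator, uniformly in $s_0$.

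\subsection{Confinement}

\begin{lemma}\label{lem:cyl}
There is $\sigma_\ast<0$ such that every confined solution for a cylindrical profile $\chi\leqslant\sigma_\ast$ satisfies $F(u)=\theta^Mv$ and $|u|\leqslant\eps/2$.
\end{lemma}
\begin{proof}
The function $E$ is $O(|\tau|^{m+1/2})$ at both ends, so it vanishes. The function $V$ is bounded, so \eqref{eq:V} and Lemma~\ref{lem:linear} give $|V|\leqslant Ce^{\sigma_\ast}$.
\end{proof}

In the next two lemmas $u$ is holomorphic on an annulus. We write $u=u_-+q$ there, where $u_-$ is the part of negative degree of the Laurent series. We also write $q=q_{\leqslant k}+q_{>k}$ according to degree.

\begin{lemma}\label{lem:outer}
After decreasing $\sigma_\ast$, the following holds for each $\sigma\leqslant\sigma_\ast$ and some $\gamma(\sigma),R(\sigma)>0$. Let $u$ be a confined solution for $\chi^+_\sigma$, defined for $s\geqslant\sigma-3$. Assume $|u_-|\leqslant\gamma(\sigma)$ on $\sigma-3\leqslant s\leqslant\sigma-1$. Then $|jq|<R(\sigma)$. If also $g_k(jq)\leqslant\gamma(\sigma)$, then $u$ is strictly confined.
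\end{lemma}
\begin{proof}
The function $q$ is bounded by $\eps+\gamma(\sigma)$ on the disc $|\tau|\leqslant e^{\sigma-1}$. This bounds $jq$. Below, $o(1)$ refers to $\gamma(\sigma)\to0$ with $\sigma$ fixed.

Multiply $e^{-\kappa s}(u_-+q_{\leqslant k})=o(1)$ by a cut-off function equal to $1$ for $s\leqslant\sigma-2$ and to $0$ for $s\geqslant\sigma-1$, and subtract the result from $V$. We obtain a function $V'$ which equals $V$ on $I$ and $e^{-\kappa s}q_{>k}$ for $s\leqslant\sigma-2$. It therefore extends to a bounded function on the cylinder. By \eqref{eq:V} and Lemma~\ref{lem:linear}, $|V'|\leqslant Ce^\sigma+o(1)$. Hence $|u|\leqslant\eps/2$ on $I$.

Since $E=O(|\tau|^{m+1/2})$ at infinity, its Laurent series has no terms of degree above $m$. On the annulus, $E=F(q)-\tau^Mv+o(1)$. The function $F(q)-\tau^Mv$ is holomorphic in the disc, and its $m$-jet is $o(1)$. Cauchy's formula on the circle $s=\sigma-2$ now gives $|E|\leqslant o(1)|\tau|^m$ on $I$. By \eqref{eq:E}, $F(u)-\theta^Mv=o(1)$ uniformly on $I$.
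\end{proof}

\begin{lemma}\label{lem:inner}
Fix $\varrho,\Lambda>0$. Let $u$ be a confined solution, defined for $|\tau|\leqslant\varrho$, of one of the following two kinds.
\begin{enumerate}
\item The profile is $\chi_\sigma^-$, and the slope may be variable.
\item The profile is $\chi_{\sigma,T}$, and $u$ extends holomorphically over $\theta=0$. The Taylor coefficients in $\theta$ of $u$ up to degree $k$, and those of $F(u)-\theta^Mv$ up to degree $m$, are bounded by $e^{(m+1)\sigma}$.
\end{enumerate}
Write $u=u_-+q$ on $e^{\sigma+1}\leqslant|\tau|\leqslant\varrho$, and assume $|q|\leqslant\Lambda$. Then $u$ is strictly confined if $\sigma$ is sufficiently negative, and $g_k(jq)\to0$ as $\sigma\to-\infty$. Both statements are uniform in $u$, $T$ and $s_0$.
\end{lemma}
\begin{proof}
Constants may depend on $\varrho$ and $\Lambda$, but not on $\sigma$, $T$ or $s_0$.

Subtract $e^{-\kappa s}q_{>k}$ from $V$, cutting it off on $[\sigma+1,\sigma+2]$, where it is $O(e^{\sigma/2})$. For $s\geqslant\sigma+2$ the result is $e^{-\kappa s}(u_-+q_{\leqslant k})$, which extends to all large $s$ and is bounded. In case (2), subtract also $e^{-\kappa\chi}$ times the Taylor polynomial of $u$ of degree $k$, cutting it off on the unit interval to the left of $I$. It is $O(e^{\sigma/2})$ there as well.

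We obtain a bounded function $V'$ on the cylinder, equal to $V$ on $I$, which satisfies \eqref{eq:V} up to an error $O(e^{\sigma/2})$. Lemma~\ref{lem:linear} gives $|V'|\leqslant Ce^{\sigma/2}$, that is,
\[|u|\leqslant Ce^{(k+1)\sigma}\quad\text{on }I.\]
By Cauchy's formula on the circle $s=\sigma+1$, the coefficients of $q_{\leqslant k}$ are $O(e^\sigma)$, and $u_-\to0$ on compact subsets of $\C\setminus0$. In particular $q(0)\to0$. After shrinking $\varrho$, by an amount independent of $\sigma$, the maximum principle gives $|u|\leqslant\eps$ on the whole domain.

The function $E$ is thus defined for $0<|\tau|\leqslant\varrho$, and is uniformly bounded on $|\tau|=\varrho$. In case (1) it is $O(|\tau|^{m+1/2})$ near $0$, so $|E|\leqslant C|\tau|^{m+1}$ by the Schwarz lemma. In case (2) we have $\theta=e^T\tau$ near $0$. If $c_i$ are the Taylor coefficients of $F(u)-\theta^Mv$, the same argument gives
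\[\Big|E-\sum_{i\leqslant m}c_ie^{(i-m-\frac12)T}\tau^i\Big|\leqslant C|\tau|^{m+1}.\]
On $I$ we have $s\leqslant\chi\leqslant0$, and in case (2) also $T+s-\chi\geqslant0$. Therefore, with $c_i=0$ in case (1),
\[|F(u)-\theta^Mv|\leqslant Ce^{(m+1)\chi}+\sum_{i\leqslant m}|c_i|e^{(i-m-\frac12)(T+s-\chi)+i\chi}\leqslant Ce^{(m+1)\sigma}\quad\text{on }I.\]
Since $m+1>AM$, the solution is strictly confined for $\sigma\ll0$.

Finally, $E=F(u)-\tau^Mv$ for $s\geqslant\sigma+1$. Hence every limit $q_\infty$ of the functions $q$, as $\sigma\to-\infty$, satisfies $F(q_\infty)-\tau^Mv=O(\tau^{m+1})$ and $\ord q_\infty>k$. This proves $g_k(jq)\to0$.
\end{proof}

\subsection{Moduli spaces}\label{sec:moduli}

Let $\chi=\sigma\leqslant\sigma_\ast$ be constant. By Lemma~\ref{lem:cyl}, confined solutions satisfy $F(u)=e^{M\sigma+iMt}v$. For such maps, \eqref{eq:main} is Floer's equation in the mapping torus formed by these fibres. The complex structure is $i$, the connection is orthogonal to the fibres, and the Hamiltonian is $-\kappa\rho+G_t$. For a generic small $G_t$ the data are regular \cite{FHS}. Confined solutions stay away from $|z|=\eps$, so they define a finitely generated Floer complex $CF_\ast(\sigma,\kappa)$.

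For the other profiles, the usual theory of operations on Floer complexes \cite{PSS} applies to confined solutions, for the following reasons.

\emph{Compactness.} The right-hand side of \eqref{eq:main} is smooth and bounded, so all derivatives of $u$ are bounded on $I$. On an end or a long neck where $\chi=\sigma$, the Fourier modes of $F(u)-\theta^Mv$ have half-integer exponents, by \eqref{eq:E}. They decay exponentially away from the boundary of that region. Up to an exponentially small error, $u$ therefore solves Floer's equation in the mapping torus. The action of $u(s,\cdot)$ is bounded by the $C^1$-bound, and hence so is the energy. It follows that solutions converge to orbits and that the moduli spaces are compact up to breaking. The three lemmas above prevent a sequence from reaching the boundary of the confined region.

\emph{Linear theory.} Along an orbit or a Floer trajectory, the linearization of \eqref{eq:main} is triangular with respect to $\ker dF\subset\C^n$. One diagonal block is the linearized Floer operator. The other is $\D+m+\hf$ on $\C^c$, which is invertible and complex linear. Thus the asymptotic operators have no imaginary spectrum, regular Floer trajectories are regular as maps to $\C^n$, and the orientation lines agree. Fredholm theory and gluing are then the usual ones.

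\emph{Transversality.} We add to the equation a generic inhomogeneous term supported near the transition regions of the profile. Confined solutions, and their translates, are precompact in $C^\infty_{loc}$. So, if the term is small, the conclusions of the three lemmas persist with $\frac34$ in place of $\hf$.

In particular, a cylindrical profile $\chi\leqslant\sigma_\ast$ defines a chain map between the complexes at its two limit levels. These profiles form a convex set, which is closed under concatenation and under $s\mapsto-s$. By the usual homotopy argument, each of these maps is an isomorphism on homology. A constant profile with variable slope defines the continuation map
\[\mathfrak c:CF_\ast(\sigma,\kappa')\to CF_\ast(\sigma,\kappa),\qquad\kappa\leqslant\kappa'.\]

\subsection{Construction}

\begin{definition}
A \textbf{$\Phi$-curve} at level $\sigma$ is a confined solution for $\chi^+_\sigma$ that extends holomorphically over $\tau=0$. Its $m$-jet there is denoted by $j_0(u)$. A \textbf{$\Psi$-curve} at level $\sigma$ is a confined solution for $\chi^-_\sigma$ with $u=O(|\tau|^m)$ as $\tau\to\infty$. The polynomial part of its Laurent series is denoted by $j_\infty(u)$.
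\end{definition}

Near $\tau=\infty$ a $\Psi$-curve is a holomorphic section of $\mathcal O(m)^n$, so both problems are Fredholm. The $\Psi$-curves asymptotic to an orbit $x$ form a space of dimension $|x|+d$. Indeed, the block on $\C^c$ has index zero, since it allows only modes of degree above $m$ at $-\infty$. For the other block it is enough to check the model with fibre $\C^N$ and Hamiltonian $-\rho/2$. There the orbit has degree $-N$, and the solutions are the modes $1,\ldots,m$, which span a space of real dimension $2mN$.

\begin{theorem}\label{thm:twisted}
For all sufficiently negative $\sigma$, there are isomorphisms
\[H_j\big(CF(\sigma,k+\hf)\big)\cong H^{BM}_{j+d}\big(\X^{>k}\big),\qquad0\leqslant k\leqslant K,\]
under which $\mathfrak c$ corresponds to the map induced by $\X^{>k'}\subset\X^{>k}$.
\end{theorem}

\begin{proof}
We make the following choices, in this order, and for all $k$ at once.
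\begin{itemize}
\item A level $\sigma_2\leqslant\sigma_\ast$.
\item Blocks $\N_k$ with parameters $R>R(\sigma_2)$ and $\gamma<\gamma(\sigma_2)$.
\item Any level $\sigma_1\ll\sigma_2$ so negative that Lemma~\ref{lem:inner} gives strict confinement and $g_k<\gamma/2$ wherever it is used below. Its constants $\varrho$ and $\Lambda$ will depend only on $\sigma_2$ and $R$.
\item Blocks $\N_k'$ with parameters $R'\gg R$ and $\gamma'\ll\gamma$, depending on $\sigma_1$.
\end{itemize}
We take $R'$ larger than the $m$-jet at $\theta=0$ of any confined solution for $\chi^+_{\sigma_1}$ or $\chi_{\sigma_1,T}$ that is holomorphic there. We take $\gamma'$ so small that jets in $\N'_k$ satisfy the hypotheses of Lemmas~\ref{lem:outer} and~\ref{lem:inner}(2) at level $\sigma_1$.

\emph{Step 1: the maps.} Counting $\Psi$-curves at level $\sigma_1$ with $j_\infty(u)$ in the stable manifold of a critical point defines a chain map
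\[\Psi:CF_\ast(\sigma_1,\kappa)\to CM_{\ast+d}(\N_k).\]
Here stable manifolds avoid the exit face, and $j_\infty(u)$ avoids the other face by Lemma~\ref{lem:inner}. Counting $\Phi$-curves with $j_0(u)$ in the unstable manifold of a critical point defines chain maps
\[\Phi':CM_{\ast+d}(\N_k')\to CF_\ast(\sigma_1,\kappa),\qquad\Phi:CM_{\ast+d}(\N_k)\to CF_\ast(\sigma_2,\kappa).\]
Here unstable manifolds avoid the entry face, and $j_0(u)$ avoids the exit face by the choice of $R'$ and $R$.

\emph{Step 2: $\Psi\Phi'$ is an isomorphism on homology.} Consider confined solutions for $\chi_{\sigma_1,T}$, $T\in[0,\infty)$, which are holomorphic at $\theta=0$ and are $O(|\tau|^m)$ at infinity. Require that the jet in $\theta$ at $0$ lie in an unstable manifold of $\N'_k$, and that $j_\infty(u)$ lie in a stable manifold of $\N_k$. By Lemma~\ref{lem:inner}(2), these spaces define a chain homotopy. The end $T=\infty$ gives $\Psi\Phi'$.

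At $T=0$ the equation is $\D u=0$, its solutions are the polynomials $a\in\mathcal J$, and both jets are equal to $a$. Every $a\in\N'_k$ with $|a|\leqslant R$ is confined, since $F(a)-\tau^Mv$ is $O(\tau^{m+1})$ up to an error controlled by $\gamma'$. So we are counting intersections of unstable manifolds in $\N'_k$ with stable manifolds in $\N_k$. This induces the natural map
\[H_\ast(\N'_k,\N'^-_k)\to H_\ast\big(\N_k',\N_k'\cap\{|a|\geqslant R\}\big)\to H_\ast(\N_k,\N_k^-),\]
which is the identity of $H^{BM}_\ast(\X^{>k})$.

\emph{Step 3: $\Phi\Psi$ is an isomorphism on homology.} Join a $\Psi$-curve $u_1$ to a $\Phi$-curve $u_2$ by a flow line in $\N_k$, and shrink its length to zero. This shows that $\Phi\Psi$ is homotopic to the count of pairs with $j_\infty(u_1)=j_0(u_2)\in\N_k$. We deform this matching condition into an equation for a single map.

Let $u$ be a map on the cylinder that is holomorphic on $\sigma_1+1\leqslant s\leqslant\sigma_2-1$. Split its Laurent series there as $u=u_-+a+u_+$, according to the degrees $<0$, $0,\ldots,m$ and $>m$. The function $u_+$ extends inwards and $u_-$ extends outwards. For $\mu\in[0,1]$ put
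\[u_1:=u-(1-\mu)u_+\quad(s\leqslant\sigma_2-1),\qquad u_2:=u-(1-\mu)u_-\quad(s\geqslant\sigma_1+1).\]
We require that $u_1$ be a confined solution for $\chi^-_{\sigma_1}$, and that $u_2$ be a confined solution for $\chi^+_{\sigma_2}$.

Equivalently, $\D u$ is the sum of the two right-hand sides, evaluated at $u_1$ and at $u_2$. Here $u_\pm$ are computed by Cauchy integrals over a fixed circle in the annulus. These integrals are smoothing, and $u_\pm$ decay exponentially towards the ends where they are used. The problem is thus a compact perturbation of a local one, with the same behaviour at the ends. Its adjoint equation is local away from the circle. By unique continuation, perturbations near the two transition regions achieve transversality.

We check the a priori bounds. The inequality $|u_1|\leqslant\eps$ on $s=\sigma_1+1$ gives $u_-=O(e^{\sigma_1-s})$ for $s\geqslant\sigma_1+2$. Lemma~\ref{lem:outer}, applied to $u_2=\mu u_-+a+u_+$, gives $|a|<R$. Moreover $a+u_+$ is bounded by $2\eps$ on the disc $|\tau|\leqslant e^{\sigma_2-1}$. Hence $a+\mu u_+$ is bounded on the disc of radius $\varrho=e^{\sigma_2-2}$, independently of $\sigma_1$ and $\mu$. Lemma~\ref{lem:inner}(1) now shows that $u_1$ is strictly confined and that $g_k(a)<\gamma/2$. By Lemma~\ref{lem:outer} again, $u_2$ is strictly confined. So the spaces with $\mu\in[0,1]$ define a chain homotopy, and $a$ always lies in the interior of $\N_k$.

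For $\mu=0$, the solutions are precisely the pairs above, by $u=u_1+u_2-a$. For $\mu=1$ we have $u=u_1=u_2$. This is equation \eqref{eq:main} for the cylindrical profile that equals $\sigma_1$ on the left, $s$ in the middle and $\sigma_2$ on the right. The solutions are confined in the middle too, by the maximum principle and because $E=0$. Their count is an isomorphism on homology, by Section~\ref{sec:moduli}.

By Step 2, $\Psi$ is surjective on homology, and by Step 3 it is injective.

\emph{Step 4: changing the slope.} Count $\Psi$-curves with slope varying from $\kappa'$ to $\kappa$ on $[s_0,s_0+1]$, for $s_0\leqslant\sigma_1+1$, with $j_\infty(u)$ in a stable manifold of $\N_k$. By Lemma~\ref{lem:inner}(1) this is a chain homotopy. As $s_0\to-\infty$ we obtain $\Psi\circ\mathfrak c$. At $s_0=\sigma_1+1$ the slope changes only where $b=0$, so we obtain the $\Psi$-curves of slope $\kappa'$. Their count is homotopic to $\Psi$ for the slope $\kappa'$, followed by the map induced by $\N_{k'}\subset\N_k$.
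\end{proof}

\section{Removing the twist}\label{sec:untwist}

Theorem~\ref{thm:twisted} concerns the loop $w=\delta e^{iMt}$ in the base, whereas Theorem~\ref{thm:main} concerns the constant loop. We show that the cone of $\mathfrak c$ is the same in both cases. We then make the corresponding comparison for jets.

\subsection{Sections over a cylinder}

For a function $w(s,t)$ of size $O(\delta)$ and a Hamiltonian $H_{s,t}$ on $\C^n$, consider maps to $B_\eps$ satisfying
\begin{equation}\label{eq:section}
F(u)=wv,\qquad\D u=P_u\nabla H(u)+Q_u\big((\D w)v\big).
\end{equation}
For $w=\delta e^{ipt}$ with $p\in\{0,M\}$, and $H$ a small perturbation of $-\kappa\rho$, the resulting Floer complex is denoted by $C^p(\kappa)$. Thus $C^M(\kappa)=CF(\sigma,\kappa)$ when $\delta=e^{M\sigma}$. In this section $o(1)$ refers to $\delta\to0$, and the perturbations needed for transversality are taken to be $o(1)$.

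Suppose that the last term of \eqref{eq:section} is $o(1)$, and that
\[|\nabla H(z)+\beta(s)z|\leqslant O(\eta|z|)+\vartheta,\]
with $\beta$ as in Lemma~\ref{lem:linear} and a constant $\vartheta$. Then Lemmas~\ref{lem:loj} and~\ref{lem:linear} give
\begin{equation}\label{eq:small}
\sup|u|\leqslant C\vartheta+o(1).
\end{equation}
For small $\vartheta$, this keeps all solutions, including those in homotopies, inside $B_{\eps/2}$.

\begin{lemma}\label{lem:standard}
For small $\delta$, the slopes $\kappa$ are admissible for $W=W_{\eps,\delta}$, and there is no Reeb orbit of period at most $\hf$. The complex $C^0(\kappa)$ computes $HF_\ast(W,-\kappa)$, and $\mathfrak c$ induces the continuation map.
\end{lemma}
\begin{proof}
Let $r$ be the Liouville coordinate, with $r=1$ on $\partial W$. Along $\partial W$, the gradient of $\hf\eps^2r$ is $|z|^2|P_zz|^{-2}P_zz=z+O(\eta|z|)$, and the Reeb field is $2\pi i$ times this vector. The statements about periods follow from Lemma~\ref{lem:periods}.

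Choose a function $\tilde\rho$ on the completion that equals $\rho$ outside a thin collar in $W$, equals $\hf\eps^2r$ near and beyond $\partial W$, and satisfies $\nabla\tilde\rho=z+O(\eta|z|)$ on $W$. Then $-\kappa\tilde\rho$ has slope $-\kappa$. Use the complex structure $i$ on $W$, extended to be of contact type at infinity.

Floer trajectories and monotone continuation trajectories stay in $W$, by the integrated maximum principle \cite[Lemma 7.2]{AS}. Indeed, the energy of the part $S$ of a trajectory outside $W$ is at most $\int_{\partial S}\lambda_0(du-X_Hdt)$. This integral is nonpositive, because along $\partial W$ the form $\lambda_0\circ i=\hf d\rho$ is a positive multiple of $dr$. By \eqref{eq:small}, all orbits and trajectories then lie in $B_{\eps/2}$, where $\tilde\rho=\rho$.
\end{proof}

\begin{proposition}\label{pro:cone}
Let $\kappa<\kappa'$. For small $\delta$, the cones of $\mathfrak c:C^p(\kappa')\to C^p(\kappa)$ for $p=0$ and $p=M$ have isomorphic graded homology.
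\end{proposition}

The first half of the proof is the action argument behind the transfer morphism \cite{Vit,Ulj}. In \cite{Ulj}, the orbits outside the support of a symplectomorphism generate complexes whose differentials may depend on it. Here we compare those complexes by counting sections over a cylinder with singular fibres, as in \cite{Sei03}.

\begin{proof}
\emph{Step 1: a Hamiltonian.} Fix a convex function $h_0$ with $h_0(x)=\kappa x$ for $x\leqslant1$ and $h_0'(x)=\kappa'$ for $x\geqslant2$. Put $h(\rho):=\rho_1h_0(\rho/\rho_1)$. Then $\nabla h=\kappa'z+O(\sqrt{\rho_1})$. Fix $\rho_1$ so small that \eqref{eq:small} keeps solutions in $B_{\eps/2}$. The action of a loop is
\[\mathcal A(x):=-\int x^\ast\lambda_0-\int H\,dt.\]

An orbit of $H=-h(\rho)$ on $X\cap B_\eps\setminus0$ satisfies $\dot x=h'\,iP_xx$, with $\rho$ constant. By Lemma~\ref{lem:periods}, $h'$ is within $\frac14$ of an integer. So the orbit lies in the shell $\rho_1<\rho<2\rho_1$, and $h'\geqslant\kappa+\frac14$ on it. Its action is at most $2\pi(h-(1-\eta^2)\rho h')$. Since $\eta$ is small, convexity bounds this by $-c_0\rho_1$ for some $c_0>0$. Perturb $H$ in the shell, keeping $H_t\leqslant-\kappa\rho$, so that the orbits on $X\cap B_\eps\setminus0$ form a finite set $\mathcal P$ of nondegenerate orbits of negative action.

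\emph{Step 2: solutions of small energy.} Consider solutions of \eqref{eq:section} with $\delta\to0$ and $\int|\partial_su|^2\to0$, where the Hamiltonian is $H_t$ and the last term is $o(1)$. The right-hand side is bounded, so the solutions are equicontinuous. A limit of translates is an $s$-independent loop $x$ in $X$, which solves Hamilton's equation wherever $x\neq0$. The flow preserves $|z|$ near the origin, so either $x\equiv0$ or $x\in\mathcal P$. By connectedness of $\R$, we obtain:
\begin{itemize}
\item[($\ast$)] If $\delta$ and the energy are small, then all loops $u(s,\cdot)$ are uniformly close to one and the same element of $\mathcal P\cup\{0\}$.
\end{itemize}
In particular, the orbits of $H$ over $w=\delta e^{ipt}$ are of two types. There is exactly one near each element of $\mathcal P$, with nearly the same action. The others, which we call inner, are $o(1)$ and have action $o(1)$. The orbits of the first type span a subcomplex $S^p$ of the Floer complex $C^p(H)$.

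\emph{Step 3: the cone.} By \eqref{eq:small}, continuation gives a quasi-isomorphism $C^p(\kappa')\to C^p(H)$. Its composition with the monotone continuation map $C^p(H)\to C^p(\kappa)$ is homotopic to $\mathfrak c$.

The monotone map vanishes on $S^p$, since all generators of $C^p(\kappa)$ have action $o(1)$. Floer trajectories and continuation trajectories between inner orbits have energy $o(1)$. The limit equations have no nonzero orbits in $\{\rho\leqslant\rho_1\}$, so, as in Step 2, these trajectories stay near the origin. There the two Hamiltonians agree, and we use the same perturbation for both. Hence the monotone map identifies $C^p(H)/S^p$ with $C^p(\kappa)$. The cone of $\mathfrak c$ is therefore quasi-isomorphic to $S^p$, shifted by one.

\emph{Step 4: comparing $S^0$ and $S^M$.} Let $w=\delta(\psi_-(s)+\psi_+(s)e^{iMt})$. Here the pair $(\psi_-,\psi_+)$ of nonnegative functions equals $(1,0)$ for $s\leqslant-1$, $(1,e^{Ms})$ near $s=0$ and $(0,1)$ for $s\geqslant1$, and $\psi_-\neq\psi_+$ for $s\neq0$. Then $w$ is holomorphic near $s=0$, its zeros are simple, and $|w|/\delta$ is bounded below away from $s=0$. By Lemma~\ref{lem:loj}, the last term of \eqref{eq:section} is $o(1)$.

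Solutions of \eqref{eq:section} are uniformly H\"older continuous with exponent $\frac34$. Since $F=O(|z|^2)$ and the zeros of $w$ are simple, neither a solution nor a limit of solutions passes through the origin. For fixed $\delta$, the solutions therefore stay in a compact set of regular points. Counting them defines a chain map $e:C^0(H)\to C^M(H)$. It has degree zero, because $dz/dF$ trivializes the determinant of $\ker dF$.

Write the equation as $\D u=\nabla H+g$, where $g$ is orthogonal to $\ker dF$. Then
\[\frac d{ds}\mathcal A(u(s,\cdot))=\int\big(-|\partial_su|^2+\langle\partial_su,g\rangle\big)\,dt.\]
The normal component of $\partial_su$ is $Q_u((\partial_sw)v)$, which vanishes for $|s|\geqslant1$. Let $\vartheta>0$. Where $|u|\geqslant\vartheta$, this component is $o(1)$ and $g$ is bounded. Where $|u|\leqslant\vartheta$, we have $|g|\leqslant C\vartheta+o(1)$ and $\langle\partial_su,g\rangle\leqslant\hf|\partial_su|^2+\hf|g|^2$. As $\vartheta$ is arbitrary, every solution from $x$ to $y$ satisfies
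\[\mathcal A(y)+\hf\int|\partial_su|^2\leqslant\mathcal A(x)+o(1).\]

So $e$ maps $S^0$ to $S^M$, and does not increase the action of elements of $\mathcal P$. A solution between elements of equal action has energy $o(1)$. By ($\ast$) it stays near a single $x\in\mathcal P$. Near $x$, the equation is a $C^\infty$-small perturbation of Floer's equation on $X$, for which the constant cylinder at $x$ is regular of index zero. By the implicit function theorem there is exactly one such solution. Thus $e:S^0\to S^M$ is triangular with diagonal entries $\pm1$, and is an isomorphism.
\end{proof}

\subsection{Deforming the jets}

The singularity is isolated, so there is $\ell\geqslant1$ such that each $z_i^\ell$ lies in the ideal generated by the components of $F$ and the maximal minors of $dF$.

\begin{lemma}\label{lem:deform}
If $0\leqslant l<k$ and $M>2k\ell$, then $H_c^\ast(\X^{>l}\setminus\X^{>k})\cong H_c^\ast\big(J_m^{(l,k]}\big)$.
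\end{lemma}
\begin{proof}
Consider the family
\[\pi:\left\{(\zeta,a)\in\C\times\mathcal J\::\:l<\ord a\leqslant k,\ F(a)\equiv\zeta\tau^Mv\bmod\tau^{m+1}\right\}\to\C.\]
The two spaces in the lemma are its fibres over $1$ and $0$. We claim that each stratum $\{\ord a=o\}$, $l<o\leqslant k$, is a topologically trivial family.

Using adjugate matrices, we find holomorphic matrices $G_i$ with
\[dF\cdot G_i=(z_i^\ell-\varphi_i)\operatorname{Id},\qquad\varphi_i\in(F).\]
Let $\Sigma$ be the set of $a\in\mathcal J$ with $\ord a=o$ and $F(a)\equiv0\bmod\tau^{o\ell+1}$. If the $i$-th coordinate of $a_o$ is nonzero, then $(z_i^\ell-\varphi_i)(a)=\tau^{o\ell}U_i(a)$ for an invertible power series $U_i(a)$. The vector
\[\xi_i(a):=j\big(\tau^{M-o\ell}U_i(a)^{-1}G_i(a)v\big)\]
satisfies $dF(a)\xi_i(a)\equiv\tau^Mv\bmod\tau^{m+1}$. Combine the $\xi_i$ into a vector field $\xi$ by a partition of unity in the variable $a_o$.

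Since $M>2o\ell$, the coefficients of $\xi$ of degree at most $o\ell$ vanish, and the coefficient of any degree depends only on coefficients of $a$ of smaller degree. Hence the flow of $\zeta\xi$ preserves $\Sigma$ and is complete. Its time-one map adds $\zeta\tau^Mv$ to $F(a)$. This proves the claim.

The sheaves $R^p\pi_!\K$ of the strata are therefore constant. Local systems are closed under kernels, cokernels and extensions, so the sheaves $R^p\pi_!\K$ of the whole family are local systems on $\C$. Their stalks are the groups $H^p_c$ of the fibres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=k$, $M=(A+2\ell)(k+2)$ and $A_0=A(A+2\ell)$. Admissibility is part of Lemma~\ref{lem:standard}. Let $\mathfrak c_p:C^p(k+\hf)\to C^p(l+\hf)$ be the continuation maps. We have isomorphisms
\begin{align*}
SH_j^{(l+\frac12,k+\frac12)}(W_{\eps,\delta})^\ast&\cong H_{1-j}(\operatorname{Cone}\mathfrak c_0)&&\text{by (F1) and Lemma~\ref{lem:standard},}\\
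&\cong H_{1-j}(\operatorname{Cone}\mathfrak c_M)&&\text{by Proposition~\ref{pro:cone},}\\
&\cong H^{BM}_{d+1-j}(\X^{>l}\setminus\X^{>k})&&\text{by Theorem~\ref{thm:twisted}.}
\end{align*}
The first and the last use that, over a field, the homology of a cone is determined by the kernel and cokernel of the map on homology. Dualize and apply Lemma~\ref{lem:deform}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
For a Liouville domain $W$, let $r_j^W(a,b)$ be the rank of $SH_j^{(0,a)}(W)\to SH_j^{(0,b)}(W)$. In a long exact sequence of finite total dimension, the ranks of the maps are determined by the dimensions of the groups. Apply Theorem~\ref{thm:main} to the windows $(0,k]$, $(0,k']$ and $(k,k']$. For small $\eps$ and $\delta$, it gives
\begin{equation}\label{eq:ranks}
\beta_j(k,k')=r_j^{W_{\eps,\delta}}(k+\hf,k'+\hf).
\end{equation}
In particular, $\beta_j(k,k')$ does not depend on $m$.

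Since $\eps$ depends on $k'$, we need to compare different radii. By Lemma~\ref{lem:loj}(1), the derivative of $\log\rho$ along the Liouville field of $X\setminus0$ is
\[1-|\nu(z)|^2/|z|^2=1-O(\rho^{1/A}).\]
The error is integrable with respect to $d\log\rho$. So the time needed to flow from radius $\eps$ to a fixed small radius $\eps_1$ is $\log(\eps_1^2/\eps^2)+O(1)$, uniformly in $\eps$. The same holds on $F^{-1}(\delta v)$ when $\delta$ is small in terms of $\eps$. Thus $W_{\eps,\delta}$ and $W_{\eps_1,\delta}$ have the same completion, and their normalized contact forms have uniformly bounded ratio.

The boundaries of the domains $W_{\eps_1,\delta}$ form a smooth family that extends to $\delta=0$. By Gray stability and Moser's argument, (F2) therefore applies to $W_{\eps,\delta}$ and a fixed Milnor fibre $W$, with a constant $C$ independent of $\eps$ and $\delta$. Together with \eqref{eq:ranks}, this gives
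\begin{align*}
r_j^W(a,b)&\leqslant\beta_j(k,k')&&\text{if }Ca<k+\hf\text{ and }C(k'+\hf)<b,\\
\beta_j(k,k')&\leqslant r_j^W(a,b)&&\text{if }C(k+\hf)<a\text{ and }Cb<k'+\hf.
\end{align*}
Hence $\lim_k\lim_{k'}\beta_j(k,k')=\lim_a\lim_br^W_j(a,b)=\dim SH_j^+(W)$.
\end{proof}

\section{Applications}

\subsection{Stability of jet schemes}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
By finite determinacy we may assume that $X$ is algebraic. A rational complete intersection singularity is canonical, so $\alpha>0$. Let $\mathfrak m$ be the maximal ideal. The pair $(X,\mathfrak m^\alpha)$ is log canonical. By inversion of adjunction for complete intersections \cite{EM}, so is $(\C^n,I_X^c\,\mathfrak m^\alpha)$ near the origin.

By the description of log canonical pairs through arcs \cite{EMY}, the arcs in $\C^n$ with order at least $m+1$ along $I_X$ and at least $k+1$ along $\mathfrak m$ have codimension at least $c(m+1)+\alpha(k+1)$. Thus
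\[\dim_\C\big(J_m\setminus J_m^{(0,k]}\big)\leqslant N(m+1)-\alpha(k+1).\]
If $2\alpha(k+1)>j+N$, this set has no compactly supported cohomology in degrees $\geqslant d-j$. Hence $H_c^{d+1-j}(J_m^{(0,k]})\to H_c^{d+1-j}(J_m)$ is an isomorphism, and the same holds for every larger value of $k$. It follows that $\beta_j(k_1,k_2)=\beta_j(k,k)=\dim H_c^{d+1-j}(J_m)$ whenever $k\leqslant k_1\leqslant k_2$. Theorem~\ref{thm:limit} finishes the proof.
\end{proof}

\subsection{Reeb orbits and conjugation}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
A variety has nonzero compactly supported cohomology if, and only if, it is nonempty. Along a jet of order $k$ on $X$, with $m>2k\ell$, some maximal minor of $dF$ vanishes to order at most $k\ell$. By Hensel's lemma, such a jet agrees to order $k$ with a formal arc in $X$. So, for large $m$, the set $J_m^{(k-1,k]}$ is nonempty exactly when $X$ contains an arc of order $k$. The first assertion now follows from Theorem~\ref{thm:main}.

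If the group is nonzero, $\partial W_{\eps,\delta}$ has a closed Reeb orbit with period in $(k-\hf,k+\hf)$. By Lemma~\ref{lem:periods} the period is within $\frac14$ of $k$. Let $\delta\to0$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
The jet schemes of conjugate singularities are conjugate, and so are their subsets $J_m^{(0,k]}$. The ranks $\beta_j(k,k')$ depend only on the characteristic of $\K$, and can be computed in \'etale cohomology. They are therefore invariant under conjugation, and Theorem~\ref{thm:limit} applies.
\end{proof}

\subsection{Examples}

\begin{example}
Let $F=z_1^2+\cdots+z_{N+1}^2$ with $N\geqslant2$, so that $W=D^\ast\mathbb S^N$. A jet of order $k$ is $\tau^ky$, where $y$ has degree at most $m-k$, $y(0)\neq0$ and $F(y)\equiv0\bmod\tau^{m+1-2k}$. These jets form an affine bundle over $X\setminus0\simeq S^\ast\mathbb S^N$, with total space of dimension $N(m+1)-k(N-1)$. Theorem~\ref{thm:main} and Poincar\'e duality give
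\[SH_j^{(k-\frac12,k+\frac12)}\cong H_{j-(2k-1)(N-1)}(S^\ast\mathbb S^N).\]
This agrees with \eqref{eq:viterbo}, since the $k$-fold great circles have Morse index $(2k-1)(N-1)$. Over $\Z_2$ each window has dimension $4$, in accordance with the formula $\dim HF(D^\ast\mathbb S^N,2\pi k+\eps)=4k+2$ of \cite{Ulj}.
\end{example}

\appendix
\section{Technical lemmas}\label{sec:tech}

\begin{lemma}\label{lem:linear}
For each $K$ there is a constant $C_K$ with the following property. Let $\beta:\R\to[\hf,K+\hf]$ be continuous. Assume that it equals a half-integer $\kappa'$ to the left of an interval of length $4$, and a half-integer $\kappa\leqslant\kappa'$ to the right of it. Then every bounded $C^1$ map $V$ from the cylinder to $\C^n$ satisfies
\[\sup|V|\leqslant C_K\sup|(\D+\beta)V|.\]
\end{lemma}
\begin{proof}
Multiplying $V$ by a function of $s$ that is bounded above and below, we may replace $\beta$ by the step function equal to $\kappa'$ for $s<0$ and to $\kappa$ for $s>0$. Put $g=(\D+\beta)V$. The Fourier coefficients satisfy
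\[V_j'=(j-\beta)V_j+g_j,\qquad|j-\beta|\geqslant\hf.\]
Since $V_j$ is bounded, it is obtained by integrating this equation from $+\infty$ where $j>\beta$, and from $-\infty$ where $j<\beta$. For $\kappa<j<\kappa'$ this means integrating from each end towards $s=0$. In every case $\sup|V_j|\leqslant2\sup|g|$, which deals with the modes $1\leqslant j\leqslant K$.

For the modes $j\leqslant0$ and $j>K$, the integral kernels add up to two geometric series. In terms of the differences $s,t$ of the variables, with $|t|\leqslant\pi$, their sum is bounded by $Ce^{-|s|/2}(1+|s+it|^{-1})$. This function is integrable on the cylinder.
\end{proof}

\begin{lemma}\label{lem:periods}
Let $x$ be a $2\pi$-periodic curve on a sphere about the origin in $\C^n$. Assume $|\dot x-aix|\leqslant Ca\eta|x|$, where $0<a\leqslant K+1$. If $\eta$ is small in terms of $C$ and $K$, then $a$ is within $\frac14$ of a positive integer.
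\end{lemma}
\begin{proof}
Integrating the derivative of $e^{-iat}x$ over one period gives $|e^{2\pi ia}-1|\leqslant2\pi Ca\eta$. The left-hand side is at least $4\operatorname{dist}(a,\Z)$. For small $\eta$ this excludes $a\leqslant\hf$, and forces $\operatorname{dist}(a,\Z)\leqslant\frac14$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loj}]
All sets and functions below are globally subanalytic. We use curve selection, together with the fact that such a function of $r>0$ is, near $0$, either zero or asymptotic to a multiple of a rational power of $r$ \cite{DM}.

(1) Let $z(s)$ be a real analytic arc in $X$ tending to $0$. The vector $\dot z$ lies in $\ker dF$, and $z/|z|-\dot z/|\dot z|\to0$. Hence $|\nu(z)|/|z|\to0$ along every arc. By curve selection this holds uniformly. So $|\nu(z)|\leqslant C_0|z|^{1+\epsilon}$ on $X\cap B_{\eps_0}\setminus0$ for some rational $\epsilon>0$.

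(2) Let $\varsigma(z)$ be the smallest singular value of $dF(z)$. By the choice of $v$, the minimum of $\varsigma(z)+|F(z)-wv|$ over $z\in B_{\eps_0}$ and $|w|=r$ is positive for small $r>0$. It is therefore at least $2r^e$ for some integer $e$. On the set
\[T_w:=\{z\in B_{\eps_0}\::\:|F(z)-wv|\leqslant|w|^{e+2}\}\]
we get $\|Q_z\|\leqslant|w|^{-e}$, and so $|Q_z(F(z)-wv)|\leqslant|w|^2$.

Let $(z(s),w(s))$ be a real analytic arc with $w(0)=0$, and with $w(s)\neq0$ and $z(s)\in T_{w(s)}$ for $s>0$. Differentiating gives $dF(\dot z)=\dot wv+O(|w|^{e+1}|\dot w|)$. Apply $Q_z$ and multiply by $w/\dot w=O(s)$. We obtain
\[|Q_z(wv)|\leqslant Cs|\dot z|+C|w|^2\to0.\]
By curve selection, $\sup_{T_w}|Q_z(wv)|\to0$ as $w\to0$.

Finally, $\nu$ is continuous near $X\setminus0$ and $|\nu(z)|\leqslant|z|$. By compactness and (1), the supremum over $T_w$ of the positive part of $|\nu(z)|-C_0|z|^{1+\epsilon}$ also tends to $0$. Both suprema are then bounded by a positive power of $|w|$, and any sufficiently large integer $A$ has the required properties.
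\end{proof}

\end{document}
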